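\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\HA}{\mathbf{HA}}
\newcommand{\pure}{\mathrm{pure}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fU}{\mathfrak U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\se}{\mathsf e}
\newcommand{\sv}{\mathsf v}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\len}{len}
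\DeclareMathOperator{\tors}{tors}

\renewcommand{\thepart}{\Roman{part}}
\numberwithin{section}{part}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corintro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}

\title{Cohomological Hall algebras of curves in surfaces and free fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the nilpotent cohomological Hall algebra of an arbitrary smooth projective curve $C$ in an arbitrary smooth surface. It is isomorphic to an explicit algebra of vertex operators, which depends only on the genus and the self-intersection of $C$. The isomorphism is given by a closed formula of Vafa--Intriligator type.

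For a curve with several smooth components, the same formula determines the action of the pure part of the Hall algebra on tautological classes. The Hecke operators that shrink or enlarge a sheaf along the components factor through mutually local fields, and these fields generate a vertex superalgebra.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth quasi-projective complex surface. A coherent sheaf on $X$ can be modified at points or along curves, and both operations define operators on the homology of moduli spaces of sheaves. The operators attached to a projective curve $Z\subset X$ are governed by the nilpotent cohomological Hall algebra (COHA) $\HA_{X,Z}$ of \cite{DPSSV1}. This is the Borel--Moore homology of the stack of sheaves set-theoretically supported on $Z$. Our aim is to compute it without assuming that $X$ is symplectic or that $Z$ is rational.

\subsection*{Hecke operators at points and along curves}

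For points, the theory started by Nakajima \cite{Na} and Grojnowski \cite{Gr} is well developed. Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} computed the COHA of zero-dimensional sheaves on any surface with pure cohomology, by letting it act faithfully on tautological classes.

Much less is known for curves. Diaconescu, Porta, Sala, Schiffmann and Vasserot \cite{DPSSV} identified $\HA_{X,Z}$ with a completed half of an affine Yangian when $Z$ is the exceptional divisor of a Kleinian resolution. Their proof rests on the McKay correspondence, so it needs a quiver. For the zero section of $T^*C$, Sala and Schiffmann \cite{SS} found generators. The COHA of a projective symplectic surface is a completed enveloping algebra \cite{DHKSV}. Jindal and Lim \cite{JL} computed the torsion COHA of a curve itself, and Jiang, Li and Zhao \cite{JLZ} obtained an affine algebra from a $(-1)$-curve by a different construction. Nakajima \cite{Na96} expected modifications along curves to form an algebra on any surface, and Feigin and Gukov \cite{FG} predicted a vertex algebra. We know of no earlier explicit description of $\HA_{X,C}$ for curves of arbitrary genus or arbitrary self-intersection.

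\subsection*{Symbols}

Throughout, $Z=C_1\cup\dots\cup C_e$ is a connected reduced projective curve with smooth components, which may meet in any way. Let $\HA^\pure_{X,Z}$ be the subalgebra of classes of lowest weight. Let $\fC_{i,m,n}$ be the smooth stack of sheaves on $C_i$ of rank $m$ and Euler characteristic $n$. A class $f\in H^*(\fC_{i,m,n})$ defines an element $\se_{i,m,n}(f)\in\HA^\pure_{X,Z}$. We omit $f$ when $f=1$.

The \emph{symbol} of a class records its integrals over the schemes of quotients $F\twoheadrightarrow Q$, where $F$ has rank $r\ge1$ and degree $d_i$ on $C_i$. It depends on two sets of variables. Let $\sH\subset\bigoplus_iH^*(C_i)$ be the image of $H^*(Z)$, and let $\pt_i$ be the point class of $C_i$.
\begin{itemize}
\item The ring $\D$ is the free supercommutative algebra on the K\"unneth components of positive degree of $\ch(F)$ along $\sH$. Its generators include $x_{i,k}=k!\int_{C_i}\ch_{k+1}(F)$ for $k\geq1$.
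\item The series $\phi(z)=\sum_{k\ge1}\phi_kz^k$ has generic even coefficients $\phi_k\in\sH$, except that $\phi_1$ has no component in $H^0$. The coordinate of $\phi_k$ along $\pt_i$ is $\phi_{i,k}$. We fix a graded section $\sH\to H^*(Z)$ and set
\[
\langle\phi,Q\rangle=\sum_k k!\int_X\phi_k\,\ch_{k+1}(Q\otimes K_X^{-1/2}).
\]
\end{itemize}
A symbol of degree $\beta\in\bigoplus\mathbb ZC_i$ is a family $\Psi=(\Psi^{r,d})$ of elements of $\D[[\phi]]$. Symbols are multiplied as normally ordered operators:
\begin{equation}\label{star}
(\Psi\star\Psi')^{r,d}=\Psi^{r,d}\,\exp\Big(-\sum_{i,j,k}(C_i\cdot C_j)\,\overleftarrow{\partial}_{\phi_{i,k}}\overrightarrow{\partial}_{x_{j,k}}\Big)\,\Psi'^{\,r,d-\beta}.
\end{equation}
Here $\beta$ is the degree of $\Psi$, and $(d-\beta)_j=d_j-\beta\cdot C_j$. The basic vertex operator, of degree $C_i$, is
\[
\sv_i(z)=z^{d_i}\exp\Big(\sum_{k\ge1}\phi_{i,k}z^k-\sum_{k\ge1}x_{i,k}\frac{z^{-k}}{k}\Big).
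\]

Fix a component $C$ of genus $g$ and drop its index. We compute modulo ideals of finite codimension in $\Q[[\phi]]$, so that the series below are Laurent series in $z^{-1}$. Let $\mathbf Y(z)=z^r-c_1(F|_C)z^{r-1}+\cdots$ be the Chern series. Its decomposition along $H^0$, $H^1$ and $H^2$ of $C$ defines $A$ and $\eta$:
\[
\log\mathbf Y(z)-\phi'(z)=\log A(z)+\eta(z)-(\log\sv)'(z)\,\pt .
\]
The series $A$ is the same for all components. Put
\[
\kappa=A'/A,\qquad \Omega=\int_C\eta^2,\qquad \lambda=-\sum_{k\ge1}\frac{w^k}{k}A^{-k}.
\]
Let $\lambda_+$ be the part of $\lambda$ that is polynomial in $z$, and let $\Res$ extract the coefficient of $z^{-1}dz$. Since $A\equiv z^r+\cdots$ modulo $\phi$, the equation $A(z)=w$ has $r$ solutions $z_1(w),\dots,z_r(w)$ in Laurent series in $w^{-1/r}$.

\subsection*{Main results}

\begin{thmintro}[\S\S\ref{s:gen}--\ref{s:formula}]\label{A}
The algebra $\HA^\pure_{X,Z}$ is topologically generated by the $\se_{i,m,n}(f)$. Taking symbols is a continuous algebra homomorphism $\Psi$, under which tautological classes act as derivatives in $\phi$. For each component, the series $\sE_m(w)=\sum_n((-1)^{m-1}w)^n\,\Psi(\se_{m,n})$ are
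\begin{align}
\sE_0(w)&=\exp\Res\Big(\lambda\,d\log\sv-\frac{w\,\Omega\,dz}{2(A-w)}+(g-1)\lambda_+\,d\lambda\Big),\label{E0}\\
\sE_m(w)&=\sE_0(w)\sum_{\substack{I\subset\{1,\dots,r\}\\|I|=m}}\ \prod_{j\in I}\Big(\sv\,e^{\Omega/2\kappa}\kappa^{g-1}e^{(2-2g)\lambda_+}\Big)(z_j)\prod_{j\ne j'\in I}(z_j-z_{j'})^{1-g}.\label{Em}
\end{align}
\end{thmintro}

Thus the image of $\Psi$ is the $\star$-algebra $\mathbb A_Z$ topologically generated by the coefficients of \eqref{E0} and \eqref{Em} and their derivatives in $\phi$. It depends only on the genera and the intersection matrix of the $C_i$. For a smooth curve nothing is lost in passing to symbols.

\begin{thmintro}[Part~\ref{p:smooth}]\label{B}
Let $C$ be a smooth connected projective curve in a smooth surface $X$.
\begin{enumerate}
\item[(i)] The algebra $\HA_{X,C}$ is pure, and $\Psi\colon\HA_{X,C}\to\mathbb A_C$ is an isomorphism. In particular $\HA_{X,C}$ depends only on the genus of $C$ and on $C\cdot C$.
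\item[(ii)] If $X$ is the total space of a line bundle on $C$, the $\Gm$-equivariant COHA is isomorphic to the $\Q[t]$-algebra topologically generated by the same series under the deformed product $\star_t$ of \S\ref{s:equiv}.
\end{enumerate}
\end{thmintro}

The operators in the opposite direction replace $F$ by a sheaf $F'$ with $F\subset F'\subset F(C_i)$. Let $\sF_{i,m}(w)$ be their generating series when $F'/F$ has rank $m$ on $C_i$; it is defined in \eqref{Fm}.

\begin{thmintro}[\S\ref{s:local}]\label{C}
Fix $r$. There are factorizations $\sE_{i,m}=\Phi^+_{i,m}\star\sE_{i,0}$ and $\sF_{i,m}=\sF_{i,0}\star\Phi^-_{i,m}$ in which the fields $\Phi^\pm_{i,m}(w)$ and all their derivatives in $\phi$ are mutually local. For instance, with $s=mm'\,C_i\cdot C_j$ and signs $\epsilon,\epsilon'$,
\[
(w-w')^{\max(0,\epsilon\epsilon's)}\Big(\Phi^\epsilon_{i,m}(w)\star\Phi^{\epsilon'}_{j,m'}(w')-(-1)^{s}\,\Phi^{\epsilon'}_{j,m'}(w')\star\Phi^\epsilon_{i,m}(w)\Big)=0 .
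\]
After a sign twist, these fields generate a vertex superalgebra.
\end{thmintro}

For a smooth curve, Theorem~\ref{B} shows that the relations among the $\Phi^+$ hold in the COHA itself. They play the role of the functional equation of Eisenstein series \cite{Ka}. For a $(-2)$-curve, the first factorization has the shape found in \cite[Theorem B]{DPSSV}. We also settle the conjecture of \cite[\S III.8.5]{DPSSV}, which is the symplectic case of the next statement.

\begin{corintro}[\S\ref{s:faithful}]
For a smooth curve $C\subset X$, define $\mathsf p_k\in\HA_{X,C}$ by $\sum_n(-w)^n\se_{0,n}=\exp(-\sum_k\mathsf p_kw^k/k)$. Then $[\mathsf p_k,\se_{1,n}]=(C\cdot C)\,\se_{1,n+k}$.
\end{corintro}

\subsubsection*{Strategy of proof}

As in \cite{MMSV}, we act on tautological classes and prove that the action is faithful. Generation comes from the stratification by Jordan types of \cite{Sch,SS}, which we extend from $T^*C$ to arbitrary neighbourhoods. The generators see only the restriction of $F$ to one smooth curve. Their symbols can therefore be computed by the localization method of Marian and Oprea \cite{MO}, followed by a re-expansion at $w=\infty$ that takes care of torsion in $F|_C$.

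Jordan types are not well ordered, so a class need not have a leading term. For faithfulness we construct a finer stratification that is well ordered. We then detect the leading term on a torus-fixed component of a Quot scheme, in the spirit of the abelianization in \cite{BFN}.

\subsection*{Further directions}

We do not prove that $\Psi$ is injective, or that $\HA_{X,Z}$ is pure, when $Z$ is reducible. In that case Theorems~\ref{A} and~\ref{C} describe the operators on tautological classes, and they do not replace the main theorem of \cite{DPSSV}. We do not treat singular components, and we prove locality only without equivariant parameters. We also do not give a presentation of $\mathbb A_Z$ by generators and relations.

\subsection*{Structure of the paper}

Part~\ref{p:gen} proves generation and constructs $\Psi$. Part~\ref{p:free} proves formulas \eqref{E0} and \eqref{Em}, and then Theorem~\ref{C}. Part~\ref{p:smooth} proves Theorem~\ref{B} and the Corollary.

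\part{Generators and symbols}\label{p:gen}

\section{Recollections}

We write $H_*$ for Borel--Moore homology with rational coefficients. For a stack locally of finite type, it is defined in each degree as the limit over quasi-compact open substacks. The terms are finite-dimensional, so these limits are exact. The COHA depends only on the formal completion $\widehat X$ of $X$ along $Z$ \cite{DPSSV1}, so we take $X$ projective.

Let $\fM=\bigsqcup\fM_\alpha$ be the reduced stack of sheaves supported on $Z$, where $\alpha=(\beta,n)$ records the support cycle and the Euler characteristic. Extensions $0\to E'\to E\to E''\to0$ form the total space of $\RHom(E'',E')[1]$. The product $a*b$ is the virtual pullback of $a\boxtimes b$ to this space, followed by proper pushforward to $\fM$; the class $a$ lives on the quotient. We do not twist it by signs. Virtual pullbacks are functorial and commute with proper pushforward \cite{Kh}. A \emph{word} is a product of elements $\se_{i,m,n}(f)$.

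We use three standard facts.
\begin{enumerate}
\item[(W)] For $\fU$ quasi-compact, $H_k(\fU)$ has weights $\ge-k$. Write $H^\pure_k$ for the part of weight $-k$. For $\mathfrak Z\subset\fU$ closed, the sequence
\[
H_*^\pure(\mathfrak Z)\to H_*^\pure(\fU)\to H_*^\pure(\fU\smallsetminus\mathfrak Z)\to0
\]
is exact. If $\fU$ is stratified by substacks with pure homology, then $H_*(\fU)$ is pure, and the homology of a closed union of strata injects into it.
\item[(H)] The ring $H^*(\fC_{m,n})$ is pure and is generated by the K\"unneth components of the Chern classes. For $m>0$ it is free on the components of positive degree. For $m=0$, direct sum embeds it in $H^*(\fC_{0,1})^{\otimes n}$ \cite{He}. The cohomology of the stack of bundles of rank $m$ and given degree is free on the components of positive degree of $c_1,\dots,c_m$ \cite{AB}.
\item[(L)] Let a torus act on a quasi-projective scheme. Pushforward from the fixed locus is an isomorphism on equivariant homology, after tensoring with the fraction field of the equivariant parameters \cite{GKM}. In the quasi-smooth case, the virtual class corresponds to the virtual class of the fixed locus divided by the Euler class of the virtual normal bundle \cite{GP}.
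\end{enumerate}

Call a morphism \emph{acyclic} if it is a composite of torsors under vector bundle stacks. It is then smooth and induces isomorphisms on cohomology and on $H_*$. Our strata are defined by fixing the classes of the terms of a canonical filtration. The stack of filtered objects maps to such a stratum properly and bijectively, and we use it in place of the stratum.

\section{Generation}\label{s:gen}

Let $\iota\colon C\to X$ be a component of genus $g$, with ideal $\cI$ and normal bundle $N$. For $E$ supported on $C$, let $E_j$ be the subsheaf killed by $\cI^j$, and put $G_j=E_j/E_{j-1}$. Multiplication by $\cI$ gives injections $G_{j+1}\to G_j\otimes N$. Hence the sheaves $S_j=G_j\otimes N^{1-j}$ form a chain $S_s\subset\dots\subset S_1$ on $C$. The \emph{Jordan type} $\tau$ of $E$ is the list of ranks $m_j$ and Euler characteristics of the $G_j$.

Restrict the derived stack of iterated extensions to the product of the stacks $\fC$ given by $\tau$. Let $\Lambda_\tau$ be the open substack on which all maps $G_{j+1}\to G_j\otimes N$ are injective. There the filtration is $(E_j)$.

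\begin{lemma}\label{jordan}
The map from $\Lambda_\tau$ to the stack of chains $S_\bullet$ is acyclic. So is the map sending a chain to $(S_j/S_{j+1})_j$. In particular $\Lambda_\tau$ is smooth, and
\[
\dim\Lambda_\tau=(g-1)\sum_j m_j^2+(C\cdot C)\sum_{i<j}m_im_j .
\]
Its cohomology is pure and is generated by tautological classes of the $G_j$.
\end{lemma}

\begin{proof}
The second map is acyclic because $\Ext^2$ vanishes on $C$. For the first we use induction on $s$. Let $E'=E/E_1$, which varies in a smooth stack $\Lambda_{\tau'}$. The complex $L\iota^*E'$ has cohomology sheaves $G_2\otimes N^{-1}$ and $E'|_C$. The latter is flat over $\Lambda_{\tau'}$, as the cokernel of the fibrewise injective map $(E'/G_2)\otimes\cI\to E'$. Adjunction gives a triangle
\[
\RHom_C(E'|_C,G_1)[1]\to\RHom_X(E',\iota_*G_1)[1]\to\RHom_C(G_2\otimes N^{-1},G_1).
\]
Its second arrow sends an extension to the map $G_2\to G_1\otimes N$, up to sign. The first term has amplitude $[-1,0]$. So $\Lambda_\tau$ is a torsor under a vector bundle stack over the stack of pairs consisting of $E'$ and an injection $S_2\to S_1$. This proves the induction step. The dimension is the virtual dimension, and the last claim follows from (H).
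\end{proof}

\begin{proposition}\label{gen}
For each quasi-compact open $\fU\subset\fM_\alpha$, restrictions of words span $H_*^\pure(\fU)$.
\end{proposition}

\begin{proof}
Suppose first that $Z=C$. Order classes of sheaves lexicographically by multiplicity and Euler characteristic. Order Jordan types by comparing the classes of all the $E_j$. These classes are upper semicontinuous, and finitely many types occur in $\fU$.

Consider a word $\se(f_s)*\dots*\se(f_1)$ whose letters have the classes of $G_s,\dots,G_1$ in the type $\tau$. It is supported on sheaves with a filtration whose $j$-th term lies in $E_j$, hence on types $\ge\tau$. Since $\Lambda_\tau$ is smooth, the word restricts on this stratum to $f_s\cdots f_1\cap[\Lambda_\tau]$. By Lemma~\ref{jordan} and (W), such classes span $H^\pure_*(\Lambda_\tau\cap\fU)$. We conclude by descending induction on $\tau$, using (W).

In general write $Z=Z'\cup C$ and use induction on the number of components; connectedness plays no role here. Let $E'\subset E$ be the largest subsheaf supported on $Z'$. Then $E''=E/E'$ lies in the open substack of sheaves supported on $C$ with no nonzero subsheaf supported on $Z'$. We have
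\[
\Ext^2(E'',E')=\Hom(E',E''\otimes K_X)^*=0 .
\]
So each stratum with fixed $\chi(E')$ is acyclic over the product of the stacks of $E''$ and of $E'$. The function $\chi(E')$ is upper semicontinuous. A product $a''*a'$ of words for $C$ and for $Z'$ is supported where $\chi(E')$ is at least the Euler characteristic of $a'$. Where equality holds, it restricts to the pullback of $a''\boxtimes a'$. We conclude as before.
\end{proof}

A PBW theorem relating a reducible curve to its components is announced in \cite{DPSSV}. We need only the weaker statement above.

\section{The symbol map}

\begin{definition}
Let $B$ be a scheme of finite type. A \emph{test family} is a perfect complex $F$ on $\widehat X\times B$ of Tor-amplitude $[-1,0]$, such that every $F_b$ is a vector bundle at the generic points of $Z$. Its type is $(r,d)$, as in the introduction.
\end{definition}

The restriction $F|_{C_i}$ is a flat family of sheaves. For $Q\in\fM$, the sheaf $\mathcal Ext^1(F_b,Q)$ has finite support, so $\RHom(F_b,Q)$ lies in degrees $0$ and $1$. Let $\pi\colon\Quot_\alpha(F)\to B$ be the scheme of quotients $F_b\twoheadrightarrow Q$ with $Q\in\fM_\alpha$. The pure quotient of $Q$ has Euler characteristic bounded below, so $Q$ is killed by a fixed power of the ideal of $Z$. Hence $\pi$ is projective. Moreover $\Quot_\alpha(F)$ is open in the total space of $\RHom(F,Q)$, which gives a virtual pullback
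\[
q^!\colon H_*(\fM_\alpha)\otimes H_*(B)\to H_*(\Quot_\alpha(F)).
\]

The kernel $F'$ of $F\to Q$ is again a test family. The derived scheme of flags $F''\subset F'\subset F$ has two descriptions. It is a Quot scheme of $F'$, and it is the pullback of the stack of extensions along $F''\mapsto F/F''$. Therefore acting by $a$ and then by $b$, and forgetting $F'$, is the same as acting by $a*b$. This is the usual Hall action on a Hecke pattern \cite{KV,DPS}.

\begin{construction}\label{con}
Fix $(r,d)$ and a degree bound $D$. Choose $k>D$, put $\rho=r+k$, and let $M\gg0$. On $Z$, let $\cB$ be a sum of $k$ fixed line bundles of degree $-\rho M$ on each component. Let $\cA=L_1\oplus\dots\oplus L_\rho$ be a sum of Poincar\'e bundles on components of $\Pic(Z)$. For $\nu<\rho$, the degrees of $L_\nu$ on the components range independently over $[-kM,-kM+D]$. The degrees of $L_\rho$ are fixed by $\deg\cA-\deg\cB=d$.

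Let a torus scale the summands of $\cA$ and $\cB$, with weights $a_\nu$ and $b_l$. Let $B_0$ be the product of the Picard varieties and the classifying stack of this torus. Let $B_1$ be the open part of the vector bundle $\Hom(\cB,\cA)$ on $B_0$ where the map is injective at the generic points of $Z$.
\end{construction}

\begin{lemma}\label{free}
The families $\cA/\cB$ over the various $B_1$ detect all elements of $\D$ of degree $\le D$. So do finitely many test families with smooth base.
\end{lemma}

\begin{proof}
For $M\gg0$, evaluation of $\Hom(\cB,\cA)$ at $D+1$ fixed points of each component is surjective. Hence the complement of $B_1$ has codimension $>D$, and $H^*(B_1)=H^*(B_0)$ in degrees $\le D$.

Set $b_l=0$. We have $c_1(L_\nu)=a_\nu+\theta_\nu+\deg L_\nu$, where $a_\nu$ and the components of $\theta_\nu$ along $\bigoplus H^1(C_i)$ are free variables. A relation of degree $\le D$ is a polynomial of degree $\le D$ in the $\deg L_\nu$. So it persists when these become variables with fixed sum. The $c_1(L_\nu)$ are then generic even elements of the algebra $\sH$, subject to that one condition. The map to their first $\rho$ power sums is \'etale where the $a_\nu$ are distinct, by the Vandermonde determinant. Thus the relation is trivial.

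Approximating the classifying stack and using Jouanolou's device, replace $B_1$ by a smooth affine variety $B$ with the same cohomology in degrees $\le D$. Let $F_0=\cA/\cB$. The obstructions to extending $F_0$ to the successive thickenings of $Z\times B$ lie in groups $\Ext^2(F_0,F_0\otimes\cO_Z(-nZ))$ \cite[Theorem 3.1.1]{Li}. These vanish, since they vanish on each fibre and $B$ is affine.
\end{proof}

The same Vandermonde argument, together with (H), shows that the cohomology of the stack of bundles on a smooth curve is detected on direct sums of line bundles.

\begin{proposition}\label{symbol}
For each $a\in\HA^\pure_{X,Z}$ there is a unique symbol $\Psi(a)$ such that
\begin{equation}\label{def}
\pi_*\big(e^{\langle\phi,Q\rangle}\cap q^!(a\boxtimes\zeta)\big)=\Psi(a)(F)\cap\zeta
\end{equation}
for all test families $F$ and all $\zeta\in H_*(B)$. The map $\Psi$ is a continuous algebra homomorphism.
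\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{free}. For a letter $\se_{i,m,n}(f)$, use the adjunction $\RHom_X(F,\iota_*Q)=\RHom_{C_i}(F|_{C_i},Q)$. It shows that the left side of \eqref{def} is obtained by base change from the universal Quot scheme over the stack of rank $r$ sheaves on $C_i$. This is a projective morphism of smooth stacks. By (H), the pushforward along it is given by an element of $\D[[\phi]]$.

Now let $F'=\ker(F\to Q)$, with $Q$ of cycle $\beta$. The map $H^*_Z(X)\to H^*(Z)$ is the intersection form in degree $2$ and is zero in other degrees. So the classes of $F'$ differ from those of $F$ only by
\[
d\mapsto d-\beta,\qquad x_{j,k}\mapsto x_{j,k}-\sum_i(C_i\cdot C_j)\,\partial_{\phi_{i,k}}\langle\phi,Q\rangle .
\]
Hence, if $a$ and $b$ have symbols, then $a*b$ has the symbol $\Psi(a)\star\Psi(b)$. In particular all words have symbols.

Let $a$ be a homogeneous pure class. Each coefficient of the desired symbol has a prescribed degree, so it is determined by finitely many test families. These meet only a quasi-compact open part of $\fM_\alpha$, on which $a$ is a combination of words by Proposition~\ref{gen}. This defines the coefficient continuously. Enlarging the open set proves \eqref{def} for any further test family.
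\end{proof}

By \eqref{def}, tautological classes act on symbols as derivatives in $\phi$. By (H), the symbols of all letters are derivatives of the $\Psi(\se_{i,m,n})$. Each graded piece of $\HA^\pure_{X,Z}$ is linearly compact, so its image is closed. Theorem~\ref{A} is thus reduced to \eqref{E0} and \eqref{Em}.

\part{Free fields}\label{p:free}

\section{The symbols of the generators}\label{s:formula}

In this section we prove \eqref{E0} and \eqref{Em}. They are identities in the cohomology of the stack of sheaves $G$ on one curve $C$. By (H) and Lemma~\ref{free}, we may check each coefficient on $G=\cA/\cB$, taking first $D$ and then $M$ large.

Every quotient $Q$ of $\cA$ has $\Ext^1(\cB,Q)=0$. The scheme $\Quot(G)$ is the derived zero locus in $\Quot(\cA)$ of a section of the bundle $\Hom(\cB,Q)$. So we must compute
\[
\sE_m(w)=\sum_n((-1)^{m-1}w)^n\,\pi_*\big(e^{\langle\phi,Q\rangle}\,e(\Hom(\cB,Q))\big)
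\]
on the Quot schemes of $\cA$ over $B_0$. Modulo our ideal in $\Q[[\phi]]$ this is a Laurent polynomial in $w$. Indeed $n$ is bounded below, and the pushforward vanishes for large $n$ for degree reasons.

Put $Y_\cA=\prod(z-a_\nu)$ and $Y_\cB=\prod(z-b_l)$, and let $\phi^0$ be the $H^0$-component of $\phi$. Then $A=Y_\cA Y_\cB^{-1}e^{-(\phi^0)'}$. For now, $z_\nu(w)$ denotes the solution of $A(z)=w$ that tends to $a_\nu$ as $w\to0$, for $1\le\nu\le\rho$. For $h$ meromorphic at $a_\nu$, the change of variables $w=A(z)$ gives
\begin{equation}\label{lagrange}
\sum_{n\in\mathbb Z}w^{n}\Res_{z=a_\nu}hA^{-n}dz=\frac{h(z_\nu)}{\kappa(z_\nu)} .
\end{equation}

\subsection{Localization}

Let $S$ be a line bundle on $C$ with $\chi(S)=n$, varying over $\Pic\times B\Gm$. Write
\[
\ell=c_1(S\otimes K_C^{-1/2})=z+\theta+n\,\pt .
\]
For a class $V$ with Chern roots $v$, let $\mathbf W_V(z)=\sum_v(z-v)(\log(z-v)-1)$. Grothendieck--Riemann--Roch gives
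\[
\langle\phi,S\rangle=\int_C\phi(\ell),\qquad e(\RHom(V,S))=\exp\int_C\mathbf W_V(\ell).
\]
Combining this with Serre duality, we get
\begin{align*}
e(\RHom(S,\cA))^{-1}&=(-1)^{\deg\cA+\rho n}\,Y_\cA(z)^{2g-2}\exp\int_C\mathbf W_\cA(\ell),\\
e(\RHom(S,S'))\,e(\RHom(S',S))&=(-1)^{n+n'}\big((z-z')(z'-z)\big)^{1-g}.
\end{align*}

The fixed quotients of $\cA$ have kernel $\bigoplus_{j\in J}S_j$, with $S_j\subset L_j$ and $|J|=\rho-m$. The $S_j$ of a given degree form the derived projective bundle of lines in $\RHom(S_j,L_j)$ over $\Pic$. Pushforward along it is $-\Res_{z=a_j}(\,\cdot\,)\,dz/e(\RHom(S_j,L_j))$. By (L), the contribution of $J$ is the iterated residue and integral of
\[
c\,\prod_{j\in J}\frac{-\,e^{-\langle\phi,S_j\rangle}}{e(\RHom(S_j,\cA))\,e(\RHom(\cB,S_j))}\prod_{j\ne j'}e(\RHom(S_j,S_{j'})),
\]
where $c=e^{\langle\phi,\cA\rangle}e(\Hom(\cB,\cA))$. The signs that depend on $n_j=\chi(S_j)$ multiply to $(-1)^{(m-1)\sum n_j}$. They cancel those in the definition of $\sE_m$.

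Taylor expansion gives
\[
\int_C(\mathbf W_G-\phi)(\ell)=-\log\sv+n\log A+\int_C\eta\theta+\frac\kappa2\int_C\theta^2 .
\]
The class $-\frac12\int_C\theta^2$ is the theta divisor. Completing the square, the exponential of the last two terms integrates over $\Pic$ to $(-\kappa)^ge^{-\Omega/2\kappa}$. We now sum over the $n_j$ using \eqref{lagrange}. With $\mathsf u=\sv e^{\Omega/2\kappa}$, the result is
\begin{equation}\label{loc}
\sE_m=c\,(-1)^{(\rho-m)\deg\cA}\big((-1)^{m-1}w\big)^{\chi(\cA)}\sum_{|J|=\rho-m}\ \prod_{j\in J}\frac{(-\kappa Y_\cA^2)^{g-1}}{\mathsf u}(z_j)\prod_{j\ne j'\in J}(z_j-z_{j'})^{1-g}.
\end{equation}

Let $\Pi(z)=\prod_\nu(z-z_\nu)$. Weierstrass preparation gives $Y_\cA(1-w/A)=U\Pi$, where $U$ is a polynomial congruent to $1$ modulo $\phi$. Since $\Pi/Y_\cA=1+O(z^{-1})$, we have $U=e^{\lambda_+}$. Differentiating at a root gives
\begin{equation}\label{disc}
\Pi'(z_\nu)=(\kappa Y_\cA/U)(z_\nu).
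\end{equation}

\subsection{The case $m=0$}

By \eqref{loc} and \eqref{disc}, $\sE_0$ is a monomial in $w$ times $\prod_\nu\big((Y_\cA U)^{g-1}/\mathsf u\big)(z_\nu)$. Since $\sE_0=1+O(w)$, only positive powers of $w$ contribute to $\log\sE_0$.

For $n>0$, the function $A^{-n}$ vanishes at the $b_l$. There $d\log\sv$ has at most simple poles, and $\Omega$ has none. So in each use of \eqref{lagrange} below, the sum of the residues at the $a_\nu$ equals $\Res$. We apply \eqref{lagrange} directly to $\Omega/2\kappa$, and to $w\partial_w\log\sv(z_\nu)$ and $w\partial_w\log Y_\cA(z_\nu)$. The positive parts of the sums over $\nu$ of $-\log\sv$, $-\Omega/2\kappa$ and $\log Y_\cA$ are respectively
\[
\Res\lambda\,d\log\sv,\qquad -\Res\frac{w\,\Omega\,dz}{2(A-w)},\qquad -\Res\lambda_+\,d\log Y_\cA .
\]
Finally,
\[
\sum_\nu\log U(z_\nu)=\Res\lambda_+\,d\log\Pi=\Res\lambda_+\,(d\log Y_\cA+d\lambda).
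\]
Adding these terms, with the factor $g-1$ on the last two, proves \eqref{E0}.

\subsection{The case $m>0$}

Divide \eqref{loc} by its value for $m=0$, and let $I$ be the complement of $J$. The prefactors give the sign $(-1)^{m\rho(1-g)}$. The ratio of the two products of differences is
\[
\Big(\prod_{j\ne j'\in I}(z_j-z_{j'})\Big/\prod_{j\in I}(-1)^{\rho-1}\Pi'(z_j)^2\Big)^{1-g}.
\]
Substituting \eqref{disc}, all signs cancel. We obtain \eqref{Em}, except that $I$ runs over subsets of all $\rho$ roots.

Both sides are rational functions of $w$, because the exponentials have nilpotent arguments and the sum is symmetric in the roots. So we may re-expand at $w=\infty$. There $r$ of the roots are those of the introduction, and the other $k$ are $b_l+O(w^{-1})$. At a root of the second kind, $\sv$ contains the factor $(z-b_l)^{\rho M}=O(w^{-\rho M})$. All other factors in a term grow at most like a power of $w$ that is independent of $M$, since $\deg G$ is fixed. For $M$ large, terms involving such a root do not affect a given coefficient. This proves \eqref{Em} and completes the proof of Theorem~\ref{A}. \qed

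\section{Locality}\label{s:local}

Fix $r$. Call a series \emph{central} if it involves none of $\phi_{i,k}$, $x_{i,k}$, $d_i$. Its $\star$-product with any symbol is the ordinary product. The series $A$, $\kappa$, $\Omega$, $\lambda$ and $z_j(w)$ are central. By \eqref{star},
\begin{equation}\label{ope}
\sv_i(z)\star\sv_j(z')=(z'-z)^{-C_i\cdot C_j}\,\sv_i(z)\sv_j(z'),
\end{equation}
expanded in powers of $z/z'$.

\begin{definition}
A \emph{vertex series} of degree $\beta$ is a finite sum of terms
\[
f(w)\,P\prod_s\sv_{i_s}(z_{j_s}(w))^{\pm1},\qquad \sum_s\pm C_{i_s}=\beta .
\]
Here $f$ is a central Laurent series in $w^{-1/r}$, and $P$ is a monomial in the derivatives $(\partial_z^l\log\sv_i)(z_j(w))$ with $l\ge1$.
\end{definition}

Derivatives in $\phi$ of vertex series are again vertex series.

\begin{lemma}\label{wick}
Let $\Phi$ and $\Phi'$ be homogeneous vertex series of degrees $\beta$ and $\beta'$. For some $p\geq0$,
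\[
(w-w')^p\big(\Phi(w)\star\Phi'(w')-(-1)^{\beta\cdot\beta'+|\Phi||\Phi'|}\,\Phi'(w')\star\Phi(w)\big)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{ope} and Wick's formula, the two terms are expansions of one expression in two different domains. Its denominator is a product of factors $z_l(w')-z_j(w)$. Let $p$ be their number. We have
\[
\frac{w'-w}{z_l(w')-z_j(w)}=\frac{A(z')-A(z)}{z'-z}\bigg|_{z=z_j(w),\ z'=z_l(w')} .
\]
The divided difference on the right has degree bounded above in both $z$ and $z'$. So it has the same expansion in both domains, and $(w-w')^p$ kills the difference.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Fix a component $C$. By \eqref{ope} and \eqref{E0},
\[
\sv(z)\star\sE_0=e^{-(C\cdot C)\lambda_+(z)}\,\sv(z)\,\sE_0 ,
\]
and similarly for a product of several $\sv(z_j)$. Adjunction and \eqref{Em} now give $\sE_m=\Phi^+_m\star\sE_0$, where
\[
\Phi^+_m=\sum_{|I|=m}\ \prod_{j\in I}\Big(\sv\,e^{\Omega/2\kappa}\kappa^{g-1}e^{-(K_X\cdot C)\lambda_+}\Big)(z_j)\prod_{j\ne j'\in I}(z_j-z_{j'})^{1-g}.
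\]
This is a vertex series.

A sheaf $F'$ with $F\subset F'\subset F(C)$ is the same as a subsheaf $S$ of $G'=F(C)|_C$. Up to signs, the series of pushforwards of $w^{-\chi(S)}e^{-\langle\phi,S\rangle}$, for $S$ of rank $m\le r$, is
\begin{equation}\label{Fm}
\sF_m(w)=\big((-1)^{r-1}w\big)^{-\chi(G')}e^{-\langle\phi,G'\rangle}\,\sE_{r-m}(w)\big|_{G'} .
\end{equation}
As in Proposition~\ref{symbol}, composing these correspondences with each other or with the previous ones gives the $\star$-product.

Passing from $F|_C$ to $G'$ leaves $A$ and $\eta$ unchanged, and multiplies $\sv$ by a central series. So \eqref{Em} shows that the ordinary quotient $\sF_m/\sF_0$ is a sum, over subsets $J$ of size $m$, of central multiples of $\prod_{j\in J}\sv(z_j)^{-1}$. It also shows that the series $f_k=\partial_{\phi_{C,k}}\log\sF_0$ are central. They are $O(w^{-1})$, because $\sF_0=1+O(w^{-1})$. Hence
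\[
\sF_0\star\sv(z_j)^{-1}=\sF_0\,\sv(z_j)^{-1}\exp\Big(-(C\cdot C)\sum_k f_k\,z_j^{-k}/k\Big),
\]
and the exponential is an invertible central series. Dividing by these factors gives a vertex series $\Phi^-_m$ with $\sF_m=\sF_0\star\Phi^-_m$.

Locality follows from Lemma~\ref{wick}, and the stated order is read off from \eqref{ope}.

To obtain fields, introduce variables $y$ dual to $\phi$. A symbol acts on polynomials $f(x,y)\in\D[y]$ by
\[
f\longmapsto\Psi(x,\partial_{y'})\,f(x-\bar y',y+y')\big|_{y'=0},\qquad \bar y'_{j,k}=\sum_i(C_i\cdot C_j)\,y'_{i,k}.
\]
Take one copy of $\D[y]$ for each element of the lattice $\bigoplus\mathbb ZC_i$, with $d$ shifted accordingly. Then $\star$ becomes composition, and our series are fields in $w^{-1}$. Twist them by a sign cocycle with commutator $(-1)^{\beta\cdot\beta'+(\beta\cdot\beta)(\beta'\cdot\beta')}$, and shift their parity by $\beta\cdot\beta$. They become mutually local in the super sense. Any set of such fields generates a vertex superalgebra, by \cite[Theorem 5.5.18]{LL} with the usual signs.
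\end{proof}

\part{The COHA of a smooth curve}\label{p:smooth}

In this part $Z=C$ is smooth.

\section{A well-ordered stratification}\label{s:fine}

Let $E^0\subset E$ be the largest zero-dimensional subsheaf, and let $P=E/E^0$. The chain $S_\bullet$ of $P$ consists of vector bundles. Let $\bar S_j$ be the saturation of $S_j$ in $S_1$, and put
\[
V_{i,j}=(S_i\cap\bar S_j)/(S_i\cap\bar S_{j+1}).
\]
For each $j$ we get a chain $V_{j,j}\subset\dots\subset V_{1,j}$ of bundles of equal rank. This rank is the number of Jordan blocks of size $j$ of $P$ at the generic point of $C$.

A \emph{fine stratum} is obtained by fixing the Jordan type of $E^0$ and the ranks and degrees of all the $V_{i,j}$. These invariants are additive in direct sums. A fine stratum is \emph{elementary} if it has exactly one block. This means either that $P=0$ and $E^0$ has one Jordan block, or that $E^0=0$ and $P$ has one generic Jordan block.

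\begin{proposition}\label{fine}
\begin{enumerate}
\item[(i)] There is an upper semicontinuous function $\mu$ from $\fM_\alpha$ to a well-ordered set, each of whose level sets is a topological disjoint union of fine strata.
\item[(ii)] Each fine stratum $\Lambda$ is smooth and has pure cohomology.
\item[(iii)] A nonzero class in $H^*(\Lambda)$ has nonzero pullback under some direct sum map $\Lambda_1\times\dots\times\Lambda_r\to\Lambda$ with all $\Lambda_\nu$ elementary.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\beta=hC$. Order $\mathbb N^5$ lexicographically, and let $\mu$ have the components
\[
\len E^0,\quad\sum_{j\le\len E^0}\len E^0_j,\quad\sum_{j\le h}\operatorname{mult}P_j,\quad\sum_{j\le h}\len\tors(P/\cI^jP),\quad\sum_{i<j}\len\tors(S_i/S_j).
\]
On a level set of the preceding components, each summand is upper semicontinuous. For the fourth component, note that $\cI^jP\cong(P/P_j)(-jC)$. So its $j$-th summand equals
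\[
\chi(P_j)+\chi(\overline{\cI^jP})+\text{constant},
\]
where the bar denotes saturation. Both Euler characteristics can only increase under specialization.

If a sum of upper semicontinuous functions is constant, each of them is locally constant. Thus on a level set of $\mu$ the Jordan type of $E^0$, the classes of the $P_j$, and the degrees of the $S_i\cap\bar S_j$ are locally constant.

(ii) Since $\Ext^2(P,E^0)=0$, the stratum is acyclic over the product of the strata of $E^0$ and of $P$. By Lemma~\ref{jordan}, the first is acyclic over a product of stacks $\fC_{0,n}$, and the second is acyclic over its stack of chains $S_\bullet$.

The chain $S_\bullet$ is an iterated extension of the chains $V_{\bullet,j}$. For two chains $S'_\bullet$ and $S''_\bullet$, the group $\Ext^2(S''_\bullet,S'_\bullet)$ is the cokernel of
\[
\bigoplus_i\Ext^1(S''_i,S'_i)\to\bigoplus_i\Ext^1(S''_{i+1},S'_i).
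\]
It vanishes because the maps $S''_{i+1}\to S''_i$ are injective. So $\Lambda$ is acyclic over a product of stacks $\fC_{0,n}$ and of stacks $\mathfrak N$ of chains of bundles of equal rank.

Refine such a chain to one whose successive quotients have length one. This gives a proper, generically finite, surjective map $\widetilde{\mathfrak N}\to\mathfrak N$ of smooth stacks, which is injective on cohomology. The stack $\widetilde{\mathfrak N}$ is an iterated projective bundle over the product of a stack of bundles and a power of $C$. Hence its cohomology is pure.

(iii) For $\fC_{0,n}$ use (H). For $\widetilde{\mathfrak N}$, use the projective bundle formula and the remark after Lemma~\ref{free}. They show that a nonzero class stays nonzero when the bundle is restricted to some family of direct sums of line bundles. The resulting cohomology is free over the equivariant parameters of the summands. So the class is nonzero on the fixed locus, which consists of direct sums of chains of rank one.
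\end{proof}

By (i), every nonzero class on $\fM_\alpha$ has a \emph{leading level}: the least $\mu_0$ such that its restriction to the open set $\{\mu\le\mu_0\}$ is nonzero. The class vanishes on $\{\mu<\mu_0\}$, because a quasi-compact open set meets finitely many levels. So its restriction to $\{\mu\le\mu_0\}$ is pushed forward from the level set. Applying this to each weight-graded piece of $\HA_{X,C}$, we deduce from (ii) that $\HA_{X,C}$ is pure.

\section{Hilbert schemes}

Let $\Hilb^n_C$ be the scheme of length $n$ subschemes $\xi\subset X$ supported on $C$. Define nested divisors $D_l$ on $C$ by $\cI^l\cO_\xi/\cI^{l+1}\cO_\xi\cong\cO_{D_l}$. Let $H_\tau$ be the stratum where $\cO_\xi$ has Jordan type $\tau$, with $k_l$ blocks of size $l$. Then $H_\tau$ is smooth of dimension $n$, and
\[
H_\tau\to\prod_l\Sym^{k_l}C,\qquad \xi\mapsto(D_{l-1}-D_l)_l ,
\]
is a fibration in affine spaces. Indeed, this assertion is local in the analytic topology near finitely many points of $C$. For $X=T^*C$ it is the Bia{\l}ynicki-Birula decomposition described in \cite[Chapter 7]{Na}.

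By (W), unions of these strata have pure homology. By Macdonald's formula for symmetric products, $\dim H_*(\Hilb^n_C)$ is the number of supercommutative monomials of weight $n$ in one copy of $H_*(C)$ for each weight $k\ge1$. The next lemma is a local form of the generation theorem of \cite{LQW}.

\begin{lemma}\label{hilb}
A class in $H_*(\Hilb^n_C)$ that pairs to zero with all polynomials in the tautological classes of $\cO_\xi$ is zero.
\end{lemma}

\begin{proof}
Take $F=\cO_X$, whose Quot scheme is $\Hilb^n_C$. It suffices to find $\dim H_*(\Hilb^n_C)$ elements of the COHA of length $n$ whose symbols are linearly independent at $r=1$, $d=0$ and $\ch(F)=1$.

Define $\mathsf p_k$ as in the Corollary. The exponent in \eqref{E0} is linear in $\log\sv$. So taking the $\star$-logarithm gives
\begin{equation}\label{pk}
\Psi(\mathsf p_k)=\Res A^{-k}d\log\sv+\frac k2\Res\Omega A^{-k}dz+(\text{a function of }A).
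\end{equation}
Let $\phi^0,\phi^1,\phi^2$ be the components of $\phi$ along $H^0,H^1,H^2$. Consider \eqref{pk} and its derivatives with respect to the coordinates of $\phi_1$. At our point, keep only the terms of top degree in $\phi^2$. Up to nonzero scalars, we get the coefficients of $z^{k-1}$ in
\[
(\phi^2)'\,e^{k(\phi^0)'},\qquad (\phi^1)'\,e^{k(\phi^0)'},\qquad e^{k(\phi^0)'} .
\]
The last one is $1$ for $k=1$. Each of the others is a nonzero multiple of a coordinate of $\phi_k$, plus a polynomial in variables of smaller index. So their monomials of weight $n$ are linearly independent. By \eqref{star}, a $\star$-monomial differs from the ordinary monomial by terms of lower degree in $\phi^2$. Hence the corresponding ordered $\star$-monomials are independent too, and their number is the required one.
\end{proof}

We now attach a test family $F_\nu$ of rank one and a smooth variety $\Sigma_\nu$ to each elementary stratum $\Lambda_\nu$. Let $j$ be the size of its block.

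\emph{Zero-dimensional case.} Take $F_\nu=\cO_X$ over a point $B_\nu$, and put $n_\nu=j$. Let $\Sigma_\nu=H_{(j)}$, which parametrizes the quotients $Q_\nu=\cO_\xi$.

\emph{One-dimensional case.} Let $B_\nu$ be an affine variety fibred in affine spaces over a component of $\Pic(C)$. Let $L$ be a lift of the Poincar\'e bundle to $\widehat X\times B_\nu$, which exists as in Lemma~\ref{free}. Take $F_\nu=L\otimes\cI_\xi$ over $B_\nu\times\Hilb^{n_\nu}(X)$. For $\xi\in H_\tau$ with blocks of size $<j$, the quotient $Q_\nu=L\otimes\cI_\xi/\cI^j$ has the chain
\[
S_i=L|_C\otimes N^{1-j}(-D_{j-i}).
\]
So there is a unique choice of $\deg L$, $n_\nu$ and $\tau$ for which $Q_\nu$ lies in $\Lambda_\nu$. Put $\Sigma_\nu=B_\nu\times H_\tau$.

In both cases, Lemma~\ref{jordan} shows that $\Sigma_\nu\times B\Gm\to\Lambda_\nu$ is an isomorphism on cohomology.

\section{Faithfulness}\label{s:faithful}

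\begin{proof}[Proof of Theorem~\ref{B}(i)]
We proved purity in \S\ref{s:fine}. It remains to show that $\Psi$ is injective. Suppose that $a\ne0$ and $\Psi(a)=0$. Let $\mu_0$ be the leading level of $a$. On $\{\mu\le\mu_0\}$, write $a$ as the pushforward of a class on the level set. Let $\bar a\in H^*(\Lambda)$ be a nonzero component of that class.

Choose $\Lambda_1,\dots,\Lambda_r$ as in Proposition~\ref{fine}(iii). Let $F=\bigoplus F_\nu$, over the product $B$ of their bases, with a torus scaling the summands with weights $t_\nu$. By (L), the equivariant class $\sigma=q^!(a\boxtimes[B])$ is a sum of classes $\sigma_Y\in H_*(Y)\otimes\Q(t)$. Here $Y$ runs over the fixed loci $\prod_\nu\Quot_{\alpha_\nu}(F_\nu)$.

From now on, take $\alpha_\nu$ to be the class of $\Lambda_\nu$. In the one-dimensional case, the kernel of $F_\nu\to Q_\nu$ is $L(-jC)$ times an ideal of finite colength. Counting Euler characteristics shows that this ideal is trivial and that $\xi\subset jC$. So $Y$ is a closed union of strata of
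\[
Y'=\prod_\nu B_\nu\times\Hilb^{n_\nu}_C ,
\]
where the strata are products of the $B_\nu\times H_\tau$. We show that $\sigma_Y$ is both zero and nonzero.

\emph{Step 1: $\sigma_Y=0$.} By \eqref{def}, applied to approximations of the classifying space of the torus, $\pi_*(f\cap\sigma)=0$ for every polynomial $f$ in the tautological classes of $Q$. For $\gamma\in H^*(C)$, put
\[
y_{k,\gamma}(Q)=k!\int_X\gamma\ch_{k+1}(Q\otimes K_X^{-1/2}).
\]
On the fixed locus,
\[
y_{k,\gamma}(Q)=\sum_{\nu,l}\binom kl t_\nu^{k-l}\,y_{l,\gamma}(Q_\nu),
\]
where $l$ has a bounded range. The sequences $k\mapsto\binom kl t_\nu^{k-l}$ are linearly independent over $\Q(t)$. So each $y_{l,\gamma}(Q_\nu)$ is a linear combination of the $y_{k,\gamma}(Q)$ with $k\geq2$. This includes the classes of degree zero, which separate the different fixed loci.

Therefore $\pi_*(f\cap\sigma_Y)=0$ for every polynomial $f$ in the tautological classes of the individual $Q_\nu$. The tautological classes of $\cO_{\xi_\nu}$ are polynomials in these, with coefficients in $H^*(B_\nu)$. Push forward further to $\prod B_\nu$. By Lemma~\ref{hilb} and the K\"unneth formula, $\sigma_Y$ maps to zero in $H_*(Y')\otimes\Q(t)$. By (W), $\sigma_Y=0$.

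\emph{Step 2: $\sigma_Y\neq0$.} Let $Y^\circ\subset Y$ be the open set where $\mu(Q)\le\mu_0$. Let $Y_0\subset Y^\circ$ be the closed set where equality holds. Both are unions of strata of $Y'$, since the Jordan types of the $\xi_\nu$ determine the fine stratum of $Q$.

Let $\Quot_\Lambda$ be the open part of the total space of $\RHom(F,Q)$ over $\Lambda\times B$ where $F\to Q$ is onto. It is quasi-smooth. By base change, $\sigma$ is given over $\Lambda$ by $\bar a\cap[\Quot_\Lambda]^{\mathrm{vir}}$. By (L), the restriction $\sigma_Y|_{Y^\circ}$ is the pushforward of a class on $Y_0$. Over $\Lambda$, that class is $\bar a$ times the virtual class of the fixed locus, divided by an invertible Euler class. By (W), pushforward from $Y_0$ to $Y^\circ$ is injective. So it is enough to show that this class is nonzero on some open subset of $Y_0$.

We take the subset $\Sigma=\prod\Sigma_\nu$. The lengths of the $\cO_{\xi_\nu}/\cI^l\cO_{\xi_\nu}$ are upper semicontinuous. Over $\Lambda$, their sum over the zero-dimensional blocks is fixed, and so is their sum over the one-dimensional blocks of each size. Hence they are locally constant, and $\Sigma$ is open in $Y_0$.

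The virtual dimension of the fixed locus along $\Sigma$ is
\[
\dim B+\sum_\nu\big(\dim\Lambda_\nu+\chi(F_\nu,Q_\nu)\big).
\]
A zero-dimensional block contributes $0+j=\dim\Sigma_\nu$. For a one-dimensional block, Lemma~\ref{jordan} gives $\dim\Lambda_\nu=-\chi(\cO_{jC})$, and $\chi(F_\nu,Q_\nu)=\chi(\cO_{jC})-n_\nu$. With its base, it contributes $\dim B_\nu+2n_\nu-n_\nu=\dim\Sigma_\nu$.

So the virtual dimension equals the actual dimension. The virtual class is therefore a positive multiple of the fundamental class of the smooth connected variety $\Sigma$. By our choice of the $\Lambda_\nu$, the pullback of $\bar a$ to $H^*(\Sigma)[t]$ is nonzero. Thus $\sigma_Y\ne0$, a contradiction.

Finally, a continuous injection from a linearly compact space is a homeomorphism onto its image. So $\Psi$ is a topological isomorphism onto $\mathbb A_C$.
\end{proof}

\begin{proof}[Proof of the Corollary]
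By \eqref{ope} and \eqref{pk},
\[
[\Psi(\mathsf p_k),\sv(z)]=(C\cdot C)\,A(z)^{-k}\,\sv(z).
\]
Similarly $[\Psi(\mathsf p_k),\Psi(\mathsf p_l)]$ is a multiple of $\Res A^{-l}d(A^{-k})$, which is zero. Since $A(z_j)=w$, the factorization $\sE_1=\Phi_1^+\star\sE_0$ gives
\[
[\Psi(\mathsf p_k),\sE_1(w)]=(C\cdot C)\,w^{-k}\,\sE_1(w).
\]
Now apply Theorem~\ref{B}(i). When $X$ is symplectic, $\mathsf p_k$ is the fundamental class of the component of punctual sheaves of length $k$, by \cite[\S III.8.3]{DPSSV}. So this is the identity conjectured there.
\end{proof}

\section{The equivariant algebra}\label{s:equiv}

Let $\varpi\colon X\to C$ be the total space of $N$, and let $\Gm$ scale the fibres with parameter $t$. We set
\[
\langle\phi,Q\rangle=\sum_k k!\int_C\phi_k\ch_k(\varpi_*Q\otimes K_C^{-1/2}).
\]
At $t=0$ this agrees with the earlier definition. Passing from $F$ to $\ker(F\to Q)$ makes the substitution
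\[
\ch(F|_C)\longmapsto\ch(F|_C)-\big(1-e^{-t-c_1(N)}\big)\ch(\varpi_*Q).
\]
Define $\Psi\star_t\Psi'$ by making this substitution in $\Psi'$, and letting the components of $\ch(\varpi_*Q)$ act on $\Psi$. Those of positive degree act as derivatives in $\phi$. Those of degree zero act as the constants given by the class $\alpha$ of $\Psi$. At $t=0$ we recover \eqref{star}.

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
The strata of \S\ref{s:gen} and \S\ref{s:fine} are invariant. Their quotients by $\Gm$ are acyclic over the same bases as before, multiplied by $B\Gm$. So purity and generation hold equivariantly, with the same proofs.

The families of Lemma~\ref{free}, pulled back along $\varpi$, are equivariant and detect $\D[t]$. So the proof of Proposition~\ref{symbol} gives a homomorphism $\Psi_t$ for the product $\star_t$, which reduces to $\Psi$ at $t=0$. The symbols of the letters are computed on $C$ alone, so \eqref{E0} and \eqref{Em} are unchanged.

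Suppose that $\Psi_t(a)=0$. By part (i), $a$ vanishes in the non-equivariant COHA. The Gysin sequence then gives $a=ta'$, and $\Psi_t(a')=0$ as well. Each repetition raises the homological degree by two. But $\fM_\alpha$ has finite dimension, by Lemma~\ref{jordan}. Hence $a=0$.
\end{proof}

\begin{thebibliography}{DPSSV1}

\bibitem[AB]{AB} M.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

\bibitem[DHKSV]{DHKSV} B.~Davison, L.~Hennecart, T.~Kinjo, O.~Schiffmann and E.~Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.

\bibitem[DPS]{DPS} D.-E.~Diaconescu, M.~Porta and F.~Sala, \emph{Cohomological Hall algebras, their categorification, and their representations via torsion pairs}, arXiv:2207.08926.

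\bibitem[DPSSV1]{DPSSV1} D.-E.~Diaconescu, M.~Porta, F.~Sala, O.~Schiffmann and E.~Vasserot, \emph{Nilpotent cohomological Hall algebras of surfaces}, arXiv:2502.19445.

\bibitem[DPSSV]{DPSSV} D.-E.~Diaconescu, M.~Porta, F.~Sala, O.~Schiffmann and E.~Vasserot, \emph{Cohomological Hall algebras of one-dimensional sheaves on surfaces and Yangians}, arXiv:2603.03386.

\bibitem[FG]{FG} B.~Feigin and S.~Gukov, \emph{$\mathrm{VOA}[M_4]$}, J. Math. Phys. \textbf{61} (2020).

\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent. Math. \textbf{131} (1998).

\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem[Gr]{Gr} I.~Grojnowski, \emph{Instantons and affine algebras I}, Math. Res. Lett. \textbf{3} (1996).

\bibitem[He]{He} J.~Heinloth, \emph{Cohomology of the moduli stack of coherent sheaves on a curve}, in: Geometry and Arithmetic, Eur. Math. Soc., 2012.

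\bibitem[JL]{JL} S.~Jindal and W.~Lim, \emph{Cohomological Hall algebras and Quot schemes of curves}, arXiv:2609.08323.

\bibitem[JLZ]{JLZ} Q.~Jiang, W.-P.~Li and Y.~Zhao, \emph{Instantons on the blown-up surface and the affine vertex algebra}, arXiv:2511.18959.

\bibitem[Ka]{Ka} M.~Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. \textbf{84} (1997).

\bibitem[Kh]{Kh} A.~Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem[KV]{KV} M.~Kapranov and E.~Vasserot, \emph{The cohomological Hall algebra of a surface and factorization cohomology}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Li]{Li} M.~Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[LL]{LL} J.~Lepowsky and H.~Li, \emph{Introduction to vertex operator algebras and their representations}, Birkh\"auser, 2004.

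\bibitem[LQW]{LQW} W.-P.~Li, Z.~Qin and W.~Wang, \emph{Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. \textbf{324} (2002).

\bibitem[MMSV]{MMSV} A.~Mellit, A.~Minets, O.~Schiffmann and E.~Vasserot, \emph{Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras}, arXiv:2311.13415.

\bibitem[MO]{MO} A.~Marian and D.~Oprea, \emph{Virtual intersections on the Quot scheme and Vafa--Intriligator formulas}, Duke Math. J. \textbf{136} (2007).

\bibitem[Na96]{Na96} H.~Nakajima, \emph{Instantons and affine Lie algebras}, Nuclear Phys. B Proc. Suppl. \textbf{46} (1996).

\bibitem[Na]{Na} H.~Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem[Sch]{Sch} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. \textbf{183} (2016).

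\bibitem[SS]{SS} F.~Sala and O.~Schiffmann, \emph{Cohomological Hall algebra of Higgs sheaves on a curve}, Algebr. Geom. \textbf{7} (2020).

\end{thebibliography}

\end{document}
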